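\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\T}{{\mathbb{T}}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cX}{{\cal X}}
\newcommand{\one}{{\bf 1}}
\newcommand{\WF}{{\rm WF}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\supp}{{\rm supp}\,}
\def\pa{\partial}
\def\ra{\rightarrow}
\def\ep{\epsilon}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{theo}{Theorem}[section]
\newenvironment{demo}[1][Proof]{\noindent{\it #1.--}}{\hfill$\square$\medskip}

\begin{document}

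\title{Spectral type of pseudo-differential operators of degree $0$\\
without an escape function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $H$ be a classical self-adjoint scalar pseudo-differential operator of degree $0$
on a closed connected manifold $M$ of dimension $n\geq 2$. Its essential spectrum is
the range $J=[h_-,h_+]$ of its principal symbol $h$. Colin de Verdi\`ere and
Saint-Raymond \cite{CSR} introduced these operators as a model for internal and inertial
waves driven at a fixed frequency $\omega$, through the equation
\begin{equation}\label{equ:forced}
\frac{1}{i}\frac{du}{dt}+Hu=fe^{-i\omega t},\qquad u(0)=0,\qquad f\in C^\infty(M).
\end{equation}

If the whole energy shell $h^{-1}(\omega)$ carries an escape function, the spectrum near
$\omega$ is absolutely continuous (a.c.) apart from finitely many eigenvalues, and the
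energy of $u(t)$ grows linearly in general \cite{CSR,CdV,DZa}. On a surface this applies
when the foliation at infinity of the shell is Morse-Smale \cite{CdV}. The viscosity limits
of \cite{GZ} and the Fermi golden rule of \cite{Wa} also assume an escape function, and
embedded eigenvalues do occur under this assumption \cite{Ta}. For planar domains, the
Morse-Smale case is treated in \cite{DWZ,JW} and Diophantine frequencies in \cite{Li,CL}.

As $\omega$ varies, attractors appear and disappear. The energies without an escape function
may form a set of positive measure, which persists when $h$ is perturbed. Two of the problems
in \cite[Section 8]{CdV} lie beyond the existing theory. The first is to describe the spectrum
outside the intervals to which Mourre's method applies; it is raised there in particular when
the shell at infinity is a torus with a global transversal. The second is to show that a
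generic operator has no embedded eigenvalue.

We solve the second problem in every dimension, with no dynamical assumption, and we solve
the first one for tori. The main results are Theorems \ref{theo:every}, \ref{theo:ae} and
\ref{theo:gen}. For tori they give the following picture (Corollary \ref{coro:torus}).
\begin{itemize}
\item For {\it every} $H$, almost every frequency is of one of two kinds. Either there is an
attractor and the energy grows linearly, or the dynamics is quasi-periodic and the response
is bounded. The singular continuous spectrum, if there is any, is carried by a set of
Hausdorff dimension $0$.
\item For a {\it Baire generic} $H$, the spectrum is purely a.c.\ across all the bifurcations.
\item For {\it almost every} $H$, the spectrum is purely a.c.\ on the mode-locked intervals
and pure point on their complement. As soon as the rotation number varies there are
infinitely many embedded eigenvalues. They obey a Weyl law whose constant is the volume of
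the invariant tori.
\end{itemize}
So, on one and the same open set of operators, embedded eigenvalues are absent in the sense
of category and present in the sense of measure. This differs from the case of planar domains,
where an irrational rotation number excludes eigenvalues \cite{CL}.

In any dimension we show that a single weakly hyperbolic attractor produces a.c.\ spectrum,
whatever happens on the rest of the shell, and that this spectrum is pure for typical
operators. On a surface with a generic symbol, the only energies left undecided, up to a
null set, are those at which the foliation has saddles but no attracting or repelling point
or cycle. This requires a component of genus at least $2$.

Several classical ideas are used. Lemma \ref{lemm:radial} is a form of the radial estimates
of Melrose \cite{Me}; see \cite{DZa,DZb}. Spectral averaging and its applications come from
\cite{BS,SW,CH,JL}. The generic absence of eigenvalues is a short deduction from a theorem of
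Gordon \cite{Go} and del Rio, Makarov and Simon \cite{DMS}. On the classical side we rely on
Herman and Yoccoz \cite{He77,He79,Yo} and on Giroux \cite{Gi}, and we adapt a theorem of
Tsujii \cite{Ts}.

Section \ref{sec:class} sorts the energies into three kinds, and Section \ref{sec:results}
states the results. Sections \ref{sec:channel} and \ref{sec:typical} hold in any dimension.
Surfaces are treated in Section \ref{sec:2D} and the Weyl law in Section \ref{sec:weyl}.
Section \ref{sec:pb} lists what we have not done. Two appendices state the standard facts
that we need.

\section{Classical dynamics: three kinds of energies}\label{sec:class}

Fix a Riemannian metric on $M$. The symbol $h$ is viewed both as a function of degree $0$ on
$T^\star M\setminus 0$ and as a function on $Y:=S^\star M$. Let $\alpha$ be the contact form
induced on $Y$ by $\lambda:=p\,dq$. We write
$\cX_h=\pa_ph\,\pa_q-\pa_qh\,\pa_p$, and $\Phi_t$ for the flow of $\cX_h$. Homogeneity gives
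$\lambda(\cX_h)=0$, so that Cartan's formula yields
\begin{equation}\label{equ:cartan}
\Phi_t^\star\lambda=\lambda-t\,dh .
\end{equation}
The field $|p|\cX_h$ projects to a field $W$ on $Y$. It is the section of $\ker\alpha$ such
that $\iota_Wd\alpha=-dh$ on $\ker\alpha$. For a regular value $\omega$ of $h$, we put
$Z_\omega:=h^{-1}(\omega)\subset Y$ and denote by $\Sigma_\omega$ the cone over $Z_\omega$.
The oriented singular foliation of $Z_\omega$ generated by $W$ is denoted by $\cF_\omega$.

\begin{defi}\label{defi:channel}
An {\rm outgoing channel} at a regular value $\omega$ is a pair $(\Omega,r)$ such that:
\begin{itemize}
\item $\Omega\subset Z_\omega$ is a compact connected domain with non-empty smooth boundary,
along which $W$ points strictly inward;
\item $r$ is a smooth positive function of degree $1$ on $T^\star M\setminus 0$, and
$\cX_hr>0$ on the cone over $\Omega$.
\end{itemize}
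An {\rm incoming channel} is an outgoing channel for $-h$ at $-\omega$. We denote by
$\cA=\cA(h)$ the set of regular values at which there is a channel of either type.
\end{defi}

The condition $\omega\in\cA(h)$ is open in $(h,\omega)$. Any attractor or repellor which is
weakly hyperbolic in the sense of \cite{CdV} gives a channel: the function $r$ is constructed
in \cite[Section 3.2.1]{CdV}, and $\Omega$ is a component of a sublevel set of a smooth
Liapounov function. In particular, {\it one hyperbolic attracting or repelling singular point
or closed leaf of $\cF_\omega$ is enough for $\omega\in\cA$}.

\begin{defi}
Let $n=2$. We denote by $\cD$ the set of regular values $\omega\in J$ such that every
component of $Z_\omega$ is a torus on which $\cF_\omega$ is smoothly conjugate to a linear
foliation with Diophantine slope. We denote by $\cE$ the set of regular values
$\omega\notin\cA$ such that $\cF_\omega$ has a singular point.
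\end{defi}

Here $\varrho$ is Diophantine if $|\varrho-a/b|\geq cb^{-\tau}$ for some $c,\tau>0$ and all
fractions $a/b$. The Borel sets $\cA$, $\cD$, $\cE$ are disjoint and depend only on $h$.

We need the shape of the singular points. In a Darboux chart $w=(x,y,z)$, the bundle
$\ker\alpha$ has the frame $(E_a)$ made of the fields $\pa_{x_j}+\frac12y_j\pa_z$ and
$\pa_{y_j}-\frac12x_j\pa_z$. Up to a non-zero factor,
$W=\sum{\mathbb J}_{ab}(E_bh)E_a$, with ${\mathbb J}$ the standard symplectic matrix. The
antisymmetric part of the matrix $(E_aE_bh)$ is $\pm\frac12(\pa_zh){\mathbb J}$; call $S$ its
symmetric part. At a singular point of $\cF_\omega$, the linearization of $W$ on
$TZ_\omega=\ker\alpha$ is therefore a non-zero multiple of
\begin{equation}\label{equ:lin}
{\mathbb J}S+c\,{\rm Id},\qquad c=\pm\tfrac12\pa_zh\neq 0 .
\end{equation}
If $S$ is definite, ${\mathbb J}S$ has imaginary spectrum, so the point is a hyperbolic sink or
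source. If $n=2$, the trace never vanishes, so a non-degenerate singular point is a saddle, a
sink or a source.

\begin{prop}\label{prop:dense}
In any dimension there is a set ${\cal O}$ of symbols, open in $C^\infty(Y)$ and dense for the
uniform norm, such that $J\setminus\cA(h)$ has measure zero for $h\in{\cal O}$.
\end{prop}

\begin{demo}
Let $h_0$ and $\ep>0$ be given. Take finitely many closed intervals $I_i$ of length $\ep$, each
meeting the range of $h_0$, whose interiors have as union an interval $]a,b[$ containing that
range. We can assume that $a$ and $b$ each belong to only one $I_i$. In small disjoint Darboux
balls, change $h_0$ by $O(\ep)$ so that, on a smaller concentric ball, it becomes
$c_i\pm C_i|w|^2$ with range $I_i$. We choose the signs and the interpolation so that the new
symbol has range $[a,b]$ and takes each of the values $a,b$ only at the center of one ball.

In each smaller ball, $W$ vanishes exactly on the $z$-axis, where $S=\pm2C_i{\rm Id}$. The
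equations $E_ah=0$ cut out this arc transversally. For every $h$ close to the new symbol, the
arcs persist, $S$ remains definite on them, and they contain the points where $h$ is extremal.
Hence $h$ takes all its values on these arcs. By (\ref{equ:lin}), every regular value in $J$
belongs to $\cA(h)$, and Sard's theorem concludes the proof.
\end{demo}

\section{Spectral theory: the results}\label{sec:results}

Put $\Lambda:=(1-\Delta)^{1/2}$. The Sobolev spaces are denoted by $\cH^\sigma$, with norms
$\|\cdot\|_\sigma$, and we fix once and for all $s>n/2$. We write $\cR(z):=(H-z)^{-1}$,
$\mu_f$ for the spectral measure of $f$, and $|E|$ for the Lebesgue measure of $E\subset\R$.

Let $\Psi^0$ be the real vector space of classical self-adjoint operators of degree $0$, with
its usual topology. It is given by the $C^\infty$ norms of the homogeneous terms of the symbol,
the symbol norms of the remainders, and the $C^\infty$ norms of the kernel away from the
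diagonal. This is a separable Fr\'echet space. The smoothing operators form a closed subspace
$\Psi^{-\infty}$.

\begin{theo}[Every operator]\label{theo:every}
Let $H\in\Psi^0$.
\begin{enumerate}
\item In any dimension, for almost every $\omega\in\cA$ there is a non-zero non-negative
Hermitian form $c_\omega$ such that the solution of (\ref{equ:forced}) satisfies
$\|u(t)\|^2/t\ra c_\omega(f)$ as $t\ra+\infty$, for every smooth $f$. Every Borel subset of
$\cA$ of positive measure carries a.c.\ spectrum.
\item If $n=2$, there is a Borel set $\cD_H\subset\cD$, with $\cD\setminus\cD_H$ of Hausdorff
dimension $0$, such that the following holds for $H$ and for every $H+V$ with
$V\in\Psi^{-\infty}$. The spectrum in $\cD_H$ is pure point, with smooth eigenfunctions and
finite multiplicities. If $\omega\in\cD_H$ is not an eigenvalue, the operator minus $\omega$
is a bijection of $C^\infty(M)$, and $u(t)$ is bounded in $L^2$.
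\item If $n=2$, the set $J\setminus(\cA\cup\cD\cup\cE)$ has Hausdorff dimension $0$.
\end{enumerate}
\end{theo}

We now give a meaning to ``almost every operator''. Let $(e_k)_{k\geq1}$ be an orthonormal
basis of eigenfunctions of $\Lambda$, in increasing order of the eigenvalues. Consider the random
smooth function $\sum_ke^{-k}\zeta_ke_k$, with $\zeta_k$ independent and uniform in the unit
disc. Let $f_1,f_2,\dots$ be independent copies of it. Let $t_0,t_1,\dots$ be uniform in
$[-1,1]$, independent of each other and of the $f_j$. For $\eta>0$ put
\begin{equation}\label{equ:random}
V:=\eta\sum_{j\geq1}2^{-j}t_j\langle\cdot,f_j\rangle f_j,\qquad Q:=\eta t_0\Lambda^{-1}+V .
\end{equation}
The law of $Q$ has compact support in $\Psi^0$, and this support shrinks to $0$ with $\eta$.
A property holds for {\it almost every operator} if, for each $H$ and each $\eta$, it holds
almost surely for $H+Q$. Such a property is prevalent in the sense of \cite{HSY}. Note that
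$H+Q$ and $H$ have the same principal symbol.

\begin{theo}[Almost every operator]\label{theo:ae}
Let $H\in\Psi^0$ and $\eta>0$.
\begin{enumerate}
\item In any dimension, the spectrum of $H+Q$ in $\cA$ is almost surely purely a.c. Any fixed
null subset of $\R$ has almost surely a zero spectral projector.
\item If $n=2$, the spectrum of $H+Q$ in $\cD$ is almost surely pure point, with smooth
eigenfunctions and finite multiplicities. Hence there is almost surely no singular continuous
spectrum in $J\setminus\cE$.
\item Let $n=2$ and let $I\subset J$ be a compact interval of regular values. Let
$(\varphi_k)$ be an orthonormal basis of the span of the eigenfunctions of $H+Q$ with
eigenvalue in $\cD\cap I$. Then, in probability,
\[ \lim_{R\ra\infty}\frac{1}{R^2}\sum_k\|\one_{\Lambda\leq R}\,\varphi_k\|^2
=\frac{1}{4\pi^2}\,{\rm vol}\{(q,p)~|~|p|\leq1,\ h(q,p)\in\cD\cap I\}. \]
If $|\cD\cap I|>0$, there are almost surely infinitely many eigenvalues in $I$.
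\end{enumerate}
\end{theo}

\begin{theo}[Generic operator]\label{theo:gen}
There is a residual subset of $\Psi^0$ whose elements $H$ have the following properties.
\begin{enumerate}
\item In any dimension, $H$ has no eigenvalue in its essential spectrum $J$.
\item In any dimension, the spectrum is purely a.c.\ in every interval $I\subset J$ such that
$|I\setminus\cA|=0$.
\item If $n=2$, the spectrum is purely a.c.\ in every interval $I\subset J$ such that
$|I\cap\cE|=0$. This condition holds whenever $Z_\omega$ is a union of spheres and tori for
almost every $\omega\in I$.
\end{enumerate}
\end{theo}

In particular, on the open set of operators with symbol in ${\cal O}$, both the generic operator
and almost every operator have purely a.c.\ spectrum in the whole of $J$. This set is dense in
$\Psi^0$ for the $L^2$ operator norm modulo compact operators. In the situation singled out in
\cite{CdV} we get the following.

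\begin{coro}\label{coro:torus}
Let $n=2$ and let $I$ be a compact interval of regular values. Assume that, for $\omega\in I$,
$Z_\omega$ is one torus and $\cF_\omega$ is the suspension of a circle diffeomorphism depending
smoothly on $\omega$, with rotation number $\varrho(\omega)$. Let $\cM\subset I$ be the set of
energies at which $\cF_\omega$ is Morse-Smale.
\begin{enumerate}
\item For every $H$, the set $\cM$ is an essential support of the a.c.\ spectrum in $I$. The
singular continuous spectrum in $I$ is carried by a set of Hausdorff dimension $0$. For almost
every $\omega\in I\setminus\cM$, all solutions of (\ref{equ:forced}) are bounded in $L^2$.
\item For almost every operator, the spectrum is purely a.c.\ in $\cM$ and pure point in
$I\setminus\cM$. If $\varrho$ is not constant, then $|I\setminus\cM|>0$ and there are
infinitely many eigenvalues in $I$.
\item For a generic operator, the spectrum is purely a.c.\ in $I$.
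\end{enumerate}
On every closed surface, the assumptions hold with $\varrho$ non-constant for some $I$ and a
non-empty open set of symbols.
\end{coro}

\section{A channel creates absolutely continuous spectrum}\label{sec:channel}

The idea is that the backward resolvent of a source vanishes downstream of that source. If the
two boundary values of the resolvent were equal, it would vanish upstream as well, and this is
impossible. We use the semi-classical notation of Appendix \ref{app:semi} and put $P:=H-\omega$.

\begin{lemm}\label{lemm:radial}
Let $(\Omega,r)$ be an outgoing channel at $\omega$, let $C\subset\Sigma_\omega$ be the cone over
$\Omega$, and let $b>0$. Let $A,G\in\Psi^c$ satisfy
\[ \WF(G)\subset\{r<b\},\qquad \WF(A)\subset\{r\geq b\},\qquad
\WF(A)\cap\Sigma_\omega\subset C . \]
Then for every $N$, uniformly in $0<\ep\leq1$ and $g\in L^2$, the function
$u:=\cR(\omega-i\ep)Gg$ satisfies
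\[ \|Au\|\leq C_N\hbar^N\left(\|g\|+\|u\|_{-s}\right). \]
\end{lemm}

\begin{demo}
On $C$ we have $\delta\leq\cX_hr\leq\delta'$ for some $\delta,\delta'>0$. Choose $T>b/\delta$.
Then choose $b'>\delta'T$ so large that $K:=C\cap\{b\leq r\leq b'\}$ contains
$\WF(A)\cap\Sigma_\omega$. For $t\geq0$ we have $\Phi_t(K)\subset C\cap\{r\geq b\}$. Moreover
$\Phi_T(K)$ lies in the interior, relative to $\Sigma_\omega$, of the dilated set $2K$.

Take $b_0<b$ with $\WF(G)\subset\{r<b_0\}$. Take a cut-off function $\beta$, equal to $1$ near
$K$, with support so close to $K$ that
\[ \Phi_t(\supp\beta)\subset\{r>b_0\}\quad(0\leq t\leq T),\qquad
\Phi_T(\supp\beta)\cap\Sigma_\omega\subset2K . \]
Put $\hbar_j:=2^{-j}\hbar$ and $B_j:=\Op_{\hbar_j}(\beta)$. At scale $\hbar_j$, the symbol of
$B_{j+1}$ equals $1$ near $2K$. If $A'\in\Psi^c$ has its wavefront set in $\{r>b_0\}$, then
\begin{equation}\label{equ:sep}
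A'_{\hbar_j}G_\hbar=O(\hbar_j^\infty)\quad\hbox{uniformly in }j .
\end{equation}
Indeed, the families $\hbar_j^{-N}A'_{\hbar_j}$ and $G_\hbar$ are bounded in the ordinary symbol
classes of orders $N$ and $0$, and their symbols have disjoint supports.

Since $(P+i\ep)u=Gg$, we have for every $\tau>0$
\[ u=e^{-\ep\tau}e^{i\tau P}u-i\int_0^\tau e^{-\ep t}e^{itP}Gg\,dt . \]
Take $\tau=T/\hbar_j$ and apply $B_j$. By (B2) and (\ref{equ:sep}), the integral contributes
$O(\hbar_j^\infty)\|g\|$. The first term has norm at most $\|\tilde B_ju\|$, where
$\tilde B_j:=e^{-i\tau P}B_je^{i\tau P}$ is in $\Psi^c$ at scale $\hbar_j$, with wavefront set in
$\Phi_T(\supp\beta)$. The wavefront set of $\tilde B_j(1-B_{j+1})$ avoids $\Sigma_\omega$ and
lies in $\{r>b_0\}$. So (B1) and (\ref{equ:sep}) apply to this operator, and we get
\[ \|B_ju\|\leq C_0\|B_{j+1}u\|+C_N\hbar_j^N\left(\|g\|+\|u\|_{-s}\right), \]
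with $C_0$ independent of $j$, $N$, $\hbar$ and $\ep$.

The function $u$ is smooth because $P+i\ep$ is elliptic. Hence $C_0^j\|B_ju\|\ra0$. We iterate
the inequality with $2^N>C_0$ and obtain the required bound for $\|B_0u\|$. Finally, (B1) and
(\ref{equ:sep}) apply to $A(1-B_0)$.
\end{demo}

\begin{prop}\label{prop:jump}
Let $\omega\in\cA$. Assume that the limits $\cR_\pm:=\lim_{\ep\ra0^+}\cR(\omega\pm i\ep)$ exist in
the norm of operators $\cH^s\ra\cH^{-s}$. Then $\cR_+\neq\cR_-$.
\end{prop}

\begin{demo}
Replacing $H$ by $-H$ if necessary, we assume that the channel is outgoing. Suppose that
$\cR_+=\cR_-=:\cR$. Then $\cR$ is symmetric, and $\cR Pw=w$ for every smooth $w$. We have
$\|\cR Gg\|_{-s}\leq C\hbar^{-s}\|g\|$. Letting $\ep\ra0$ in Lemma \ref{lemm:radial} gives
\begin{equation}\label{equ:causal}
\|A\cR G\|_{L^2\ra L^2}=O(\hbar^\infty)
\end{equation}
for all $A,G$ as in that lemma.

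Pick $z_0$ in the interior of $C$ with $r(z_0)=1$. By (B3), $P$ is microlocally conjugate near
$z_0$ to $\hbar D_{x_1}$. Consider the function
$\hbar^{-(n-1)/4}\chi(x_1)e^{-|x'|^2/2\hbar}$, where $\chi$ has small support and equals $1$ near
$0$. Carrying it back to $M$ gives a family $w$, bounded in $L^2$, with these properties. Its
wavefront set is a short piece of the trajectory of $z_0$ and contains $z_0$. The wavefront set
of $Pw$ lies in the two ends of this piece, away from $z_0$.

Since $r$ increases along the trajectory, there is $c>0$ such that
\[ Pw=G_-g_-+G_+g_++O(\hbar^\infty). \]
Here $g_\pm$ are bounded in $L^2$, the operators $G_\pm\in\Psi^c$ are microlocalized close to the
piece of trajectory, $\WF(G_-)\subset\{r<1-c\}$ and $\WF(G_+)\subset\{r\geq1+c\}$. Let
$A\in\Psi^c$ be elliptic at $z_0$, with wavefront set close to $z_0$ and contained in
$\{|r-1|<c\}$. From $w=\cR Pw$ and the symmetry of $\cR$ we get
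\[ \|Aw\|^2=\langle A\cR G_-g_-,Aw\rangle+\langle g_+,G_+^\star\cR A^\star Aw\rangle
+O(\hbar^\infty). \]
Both terms are $O(\hbar^\infty)$, by (\ref{equ:causal}) with $b=1-c$ and $b=1+c$ respectively.
This contradicts $z_0\in\WF(w)$.
\end{demo}

\begin{demo}[Proof of Theorem \ref{theo:every}, item 1]
By (A1), the limits $\cR_\pm$ exist for almost every $\omega$. Put
\begin{equation}\label{equ:c}
c_\omega(f):=2\,\im\langle\cR_+f,f\rangle=-i\langle(\cR_+-\cR_-)f,f\rangle .
\end{equation}
This form is non-negative and continuous on $\cH^s$. It is non-zero for almost every
$\omega\in\cA$ by Proposition \ref{prop:jump}. The density of the a.c.\ part of $\mu_f$ is
$c_\omega(f)/2\pi$. Letting $f$ run through a countable dense subset of $\cH^s$, we obtain the
assertion on the a.c.\ spectrum.

The spectral theorem gives
\[ \frac{\|u(t)\|^2}{t}=\int\frac{4\sin^2(t(x-\omega)/2)}{t(x-\omega)^2}\,d\mu_f(x). \]
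By the Fej\'er-Lebesgue theorem, this tends to $c_\omega(f)$ for almost every $\omega$. We take the
same exceptional set for all $f$ in the countable dense subset. We have
$\mu_f\leq\|f\|_s^2\,\nu$, with $\nu$ the finite measure of (A2), and the Fej\'er means of $\nu$
are bounded at almost every $\omega$. So the convergence extends to all $f\in\cH^s$.
\end{demo}

\section{Typical perturbations}\label{sec:typical}

The sets and functions used below are obtained from continuous ones by countable operations. They
are Borel, and we use Fubini's theorem without further comment.

\subsection{Random perturbations}

\begin{prop}\label{prop:random}
Let $H\in\Psi^0$, let $V$ be as in (\ref{equ:random}), and let $N\subset\R$ be a Borel null set.
Almost surely, $\one_N(H+V)=0$ and the spectrum of $H+V$ in $\cA$ is purely a.c.
\end{prop}

\begin{demo}
The sequence $(f_j)$ is almost surely dense in the support of its law, so it spans a dense subspace
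of $L^2$. It is therefore enough to study the spectral measure of a single $f_j$. Fix all the
variables except $f_j$ and $t_j$, and write $H+V=H_0+t\langle\cdot,f_j\rangle f_j$. Let $\mu^t$ be
the spectral measure of $f_j$ for this operator. Lemma \ref{lemm:av} gives
\begin{equation}\label{equ:av1}
\int_\R\mu^t(E)\,dt\leq|E| .
\end{equation}
Taking $E=N$ proves the first assertion.

For almost every $\omega\in\cA$, the form (\ref{equ:c}) of $H_0$ is non-zero and non-negative. By
the Cauchy-Schwarz inequality, its zero set lies in the kernel of a non-zero continuous linear form
$\ell$ on $\cH^s$. The law of $\ell(f_j)$ has no atom, so $c_\omega(f_j)>0$ almost surely.

Put $F(z):=\langle(H_0-z)^{-1}f_j,f_j\rangle$. Let $E_+$ be the set of $\omega$ at which
$F(\omega+i0)$ exists and has positive imaginary part. By Fubini's theorem,
$|\cA\setminus E_+|=0$ for almost every $f_j$. The Borel transform of $\mu^t$ is $F/(1+tF)$, which
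has finite boundary values on $E_+$. By (A1), the singular part of $\mu^t$ gives no mass to $E_+$.
By (\ref{equ:av1}), $\mu^t(\cA\setminus E_+)=0$ for almost every $t$.
\end{demo}

Applying this to $H+\eta t_0\Lambda^{-1}$ for each $t_0$ proves item 1 of Theorem \ref{theo:ae}.

\subsection{Generic absence of embedded eigenvalues}

\begin{demo}[Proof of Theorem \ref{theo:gen}, item 1]
For $f\in L^2$ and $\ep>0$, let ${\cal U}(f,\ep)$ be the set of $H$ such that
$\mu_f(\{\omega\})<\ep$ for all $\omega\in J$. The measure $\mu_f$ depends weakly continuously on
$H$, and $h_\pm$ depend continuously on $H$. So the complement of ${\cal U}(f,\ep)$ is closed.

Let us show that ${\cal U}(f,\ep)$ is dense. Fix $H$. For each rational open interval $I$ meeting
its spectrum, the condition $\one_I(H)g\neq0$ is open and dense in $C^\infty(M)$. By Baire's
theorem there is a smooth $g$ with $\|f-g\|^2<\ep$ such that $\supp\mu_g$ is the whole spectrum.
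We apply (A3) in the cyclic subspace generated by $g$. It gives arbitrarily small $t$ for which
$H_t:=H+t\langle\cdot,g\rangle g$ satisfies $\one_{\{\omega\}}(H_t)g=0$ for all $\omega\in J$. Then
$\|\one_{\{\omega\}}(H_t)f\|^2\leq\|f-g\|^2<\ep$.

It remains to intersect the sets ${\cal U}(f,1/m)$ over $m\geq1$ and over a countable dense set
of $f$.
\end{demo}

\begin{rem}
This argument alone does not give a.c.\ spectrum. If $H$ is a Fourier multiplier on a torus, it
shows that $H+V$ has no eigenvalue in $J$ for a generic $V\in\Psi^{-\infty}$. By the Kato-Rosenblum
theorem, the spectrum of $H+V$ in $J$ is then purely singular continuous.
\end{rem}

\subsection{Generic absence of singular spectrum}

\begin{lemm}\label{lemm:usc}
Fix $H\in\Psi^0$, a smooth $f$ and a compact interval $I$. Let $m_f(V)$ be the mass given to $I$ by
the singular part of the spectral measure of $f$ for $H+V$. Then $m_f$ is upper semi-continuous on
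$\Psi^{-\infty}$.
\end{lemm}

\begin{demo}
The total mass of $I$ is upper semi-continuous, by weak convergence. We show that the a.c.\ mass is
lower semi-continuous. Let $V_k\ra V$. Put $T(z):=\Lambda^{-s}(H+V-z)^{-1}\Lambda^{-s}$, and define
$T_k$ in the same way with $V_k$. The resolvent identity reads
\[ \left(1+T(z)\Lambda^s(V_k-V)\Lambda^s\right)T_k(z)=T(z), \]
and $\Lambda^s(V_k-V)\Lambda^s\ra0$ in norm. At every $\omega$ where $T(\omega+i0)$ exists,
$T_k(\omega+i0)$ therefore exists for large $k$ and converges to it. By (A1), the a.c.\ densities
converge almost everywhere. We conclude with Fatou's lemma.
\end{demo}

\begin{prop}\label{prop:fibre}
Let $H\in\Psi^0$ and let $I$ be a compact interval contained in the closure of $\cA$. Assume that
there is a Borel set $D$, possibly empty, such that:
\begin{itemize}
\item $|I\setminus(\cA\cup D)|=0$;
\item for every $V\in\Psi^{-\infty}$, the spectrum of $H+V$ in $D$ is pure point with smooth
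eigenfunctions.
\end{itemize}
Then, for $V$ in a residual subset of $\Psi^{-\infty}$, the spectrum of $H+V$ in $I$ is purely a.c.
\end{prop}

\begin{demo}
By Lemma \ref{lemm:usc}, it suffices to show that $\{m_f<\ep\}$ is dense, for each smooth $f$ and
each $\ep>0$. The set $K:=I\setminus\cA$ is compact. Starting from any $V$, we make three
arbitrarily small smoothing perturbations.

First, by Proposition \ref{prop:random}, we make the spectral projector of the null set
$K\setminus D$ vanish. The spectral subspace of $K$ then has an orthonormal basis of smooth
eigenfunctions $\varphi_k$, with eigenvalues $\omega_k\in K$. Choose $m$ such that
$\sum_{k>m}|\langle f,\varphi_k\rangle|^2<\ep$.

Second, we add $\sum_{k\leq m}\delta_k\langle\cdot,\varphi_k\rangle\varphi_k$, with $\delta_k$ small
and $\omega_k+\delta_k\in\cA$. This moves these $m$ eigenvalues out of $K$ and changes nothing else.
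Now $\mu_f(K)<\ep$. This inequality is stable under small perturbations, because $K$ is compact.

Third, by Proposition \ref{prop:random} again, we remove the singular spectrum in $\cA$. The
resulting operator has $m_f<\ep$.
\end{demo}

\begin{lemm}\label{lemm:KU}
Let ${\cal G}\subset\Psi^0$ be a Borel set. If $\{V\in\Psi^{-\infty}~|~H+V\in{\cal G}\}$ is residual
for a residual set of $H$, then ${\cal G}$ is residual.
\end{lemm}

\begin{demo}
By the Kuratowski-Ulam theorem \cite[Theorem 8.41]{Ke}, the set of $(H,V)$ with $H+V\in{\cal G}$ is
residual in $\Psi^0\times\Psi^{-\infty}$. The homeomorphism $(H,V)\mapsto(H+V,V)$ maps it onto
${\cal G}\times\Psi^{-\infty}$. Hence ${\cal G}$ is residual.
\end{demo}

\begin{demo}[Proof of Theorem \ref{theo:gen}, item 2]
Fix a compact interval $I$ with distinct rational ends. Let ${\cal G}$ be the set of $H$ such that
either $|I\setminus\cA|>0$ or the spectrum in $I$ is purely a.c. Proposition \ref{prop:fibre} with
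$D=\emptyset$ and Lemma \ref{lemm:KU} show that ${\cal G}$ is residual. We intersect over all such
$I$. This covers the interior of an arbitrary interval, and its ends are not eigenvalues by item 1.
\end{demo}

\section{The 2D case}\label{sec:2D}

From now on $n=2$, except in Proposition \ref{prop:weyl}.

\subsection{The Poincar\'e map twists with the energy}

Let $\Theta\subset Y$ be a surface transversal to $W$ and contained in a union of regular levels.
Use coordinates $(x,\omega)$ on $\Theta$, with $\omega=h$. Where $W\neq0$, it spans
$\ker\alpha\cap TZ_\omega$. Hence $\alpha|_\Theta=\gamma\,(dx+\beta\,d\omega)$ with $\gamma\neq0$,
and we orient $x$ so that $\gamma>0$. Dividing the covectors of $\Theta$ by $\gamma$ gives a surface
$\tilde\Theta\subset T^\star M$ on which $\lambda=dx+\beta\,d\omega$.

Let $g=g_\omega(x)$ be a return map of $W$ to $\Theta$, and write $g'=\pa_xg$. The trajectory of
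$\cX_h$ issued from $(x,\omega)\in\tilde\Theta$ arrives, after a time $T(x,\omega)>0$, at the point
$(g_\omega(x),\omega)$ of $\tilde\Theta$ dilated by some factor $\sigma>0$. Since
$\lambda(\cX_h)=0$, formula (\ref{equ:cartan}) also holds for a variable time. It gives
\[ \sigma\,\big(dg+(\beta\circ g)\,d\omega\big)=dx+(\beta-T)\,d\omega . \]
Thus $\sigma=1/g'$ and $\pa_\omega g+\beta\circ g=g'(\beta-T)$. Dilating the initial point multiplies
the return time by the same factor. So for the iterates we have
\begin{equation}\label{equ:twist}
\pa_\omega g^N=(g^N)'\,(\beta-T_N)-\beta\circ g^N,\qquad
T_N=\sum_{k=0}^{N-1}\frac{T\circ g^k}{(g^k)'} .
\end{equation}
This identity replaces the transversality assumption that one usually makes on a family of circle
maps. It is the reason why item 3 of Theorem \ref{theo:every} holds for every $h$.

\medskip
\begin{demo}[Proof of Theorem \ref{theo:every}, item 3]
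The critical values of a smooth real function form a set of Hausdorff dimension $0$ \cite{Sa}. We
first discard those of $h$.

{\it Neutral closed leaves.} At a fixed point of a return map $g$ with $g'=1$, formula
(\ref{equ:twist}) gives $\pa_\omega g=-T\neq0$. The nearby fixed points therefore form a smooth curve
$\omega=\theta(x)$. Those with $g'=1$ are the critical points of $\theta$. By Lindel\"of's property,
countably many such curves account for all the non-hyperbolic closed leaves. So their energies form
a set of dimension $0$, which we also discard.

Let $\omega_0\in J$ be a remaining energy outside $\cA\cup\cE$. Then $\cF_{\omega_0}$ has no singular
point and no closed leaf. The surface $Z_{\omega_0}$ is orientable, so each of its components is a
torus. Each component has a closed transversal meeting all leaves \cite[Section 14.2]{KH}. This gives
a smooth family $g_\omega$ of circle diffeomorphisms for $\omega$ near $\omega_0$, and
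$g_{\omega_0}$ has an irrational rotation number.

{\it Monotonicity.} Let $b_k$ be the denominators of the convergents of this number. Denjoy's
inequality \cite{He79} says that $C^{-1}\leq(g_{\omega_0}^{b_k})'\leq C$, with $C$ independent of $k$.
Hence $T_{b_k}\ra+\infty$ uniformly in $x$. By (\ref{equ:twist}), for $N=b_k$ with $k$ large, a lift
$G_\omega$ of $g_\omega^N$ satisfies $\pa_\omega G_\omega\leq-1$ on an open interval
$I_0\ni\omega_0$. Its rotation number $\varrho_N(\omega)$ is non-increasing on $I_0$. Moreover, for
$\omega<\omega'$ in $I_0$ and $b\geq1$,
\begin{equation}\label{equ:mono}
G^b_{\omega'}(x)\leq G^b_\omega(x)-(\omega'-\omega).
\end{equation}

{\it Liouville numbers.} Let $\tau>3$. Suppose that $\omega\in I_0$, that $\varrho_N(\omega)$ is
irrational, and that $|\varrho_N(\omega)-a/b|<b^{-\tau}$ with $b$ large. The mean of
$G_\omega^b(x)-x$ for an invariant measure is $b\varrho_N(\omega)$. So there is $x$ with
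$|G^b_\omega(x)-x-a|<b^{1-\tau}$. By (\ref{equ:mono}), there is $\omega'$ within $b^{1-\tau}$ of
$\omega$ such that $G^b_{\omega'}(x)=x+a$.

Thus $\omega$ lies outside the interval $\varrho_N^{-1}(a/b)$, but within $b^{1-\tau}$ of one of its
ends. For a given $b$, this confines $\omega$ to $O(b)$ intervals of length $b^{1-\tau}$. The set of
$\omega$ for which it happens infinitely often has dimension at most $2/(\tau-1)$. Since $\tau$ is
arbitrary, the energies of $I_0$ with a Liouville rotation number form a set of dimension $0$.

Countably many intervals $I_0$ suffice. Outside a set of dimension $0$, the rotation numbers on all
the components are therefore Diophantine. By the theorem of Herman and Yoccoz \cite{He79,Yo}, a smooth
circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. So these
energies belong to $\cD$.
\end{demo}

\subsection{Diophantine energies}

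We first show that, at an energy of $\cD$, the operator does not couple different frequency scales.

\begin{lemm}\label{lemm:nf}
Let $\omega\in\cD$, $P=H-\omega$, and let $\Sigma$ be a component of $\Sigma_\omega$. There are a
homogeneous canonical transformation $\kappa$ from a conic neighbourhood of $\Sigma$ onto one of
$\Sigma^0=\T^2\times\R^+\xi^0\subset T^\star\T^2$, a Fourier multiplier $L$ on $\T^2$, and Fourier
integral operators $U_0,U_1$ of orders $0,1$, associated with $\kappa$ and elliptic near $\Sigma$,
such that $U_1P=LU_0$ microlocally near $\Sigma$.
\end{lemm}

\begin{demo}
The characteristic foliation of $\Sigma^0/\R^+\subset S^\star\T^2$ is linear and directed by a vector
$v\perp\xi^0$. We choose $\xi^0$ so that it is diffeomorphic to the foliation of $\Sigma/\R^+$. Then
$v$ has Diophantine slope. Two closed surfaces in contact $3$-manifolds with diffeomorphic
characteristic foliations have contactomorphic neighbourhoods, by a map sending one surface to the
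other (\cite{Gi}, \cite[Theorem 2.5.22]{Ge}). Composing with $(x,\xi)\mapsto(-x,\xi)$ if necessary,
we may assume that this map preserves the co-orientation. It then lifts to $\kappa$.

The Maslov bundle of the graph of $\kappa$ is flat and $H^2(\T^2,{\mathbb Z})$ has no torsion, so this
line bundle is topologically trivial. Hence $\kappa$ can be quantized by a classical Fourier integral
operator $U$ of order $0$ which is elliptic near $\Sigma$ \cite[Chapter 25]{Ho}. All the inverses below
are microlocal. The principal symbol of $UPU^{-1}$ and the function $v\cdot\xi$ both vanish simply on
$\Sigma^0$. So, for a suitable elliptic operator $E$ of order $1$,
\[ EUPU^{-1}=v\cdot D+\Op(a) \]
microlocally near $\Sigma^0$, where $a$ is a classical complex symbol of degree $0$.

Since $v$ is Diophantine, the equation $v\cdot\pa_xb=\langle a'\rangle-a'$ has a smooth solution $b$ for
every smooth $a'$, where $\langle a'\rangle$ is the mean over $\T^2$. If $a'$ depends smoothly and
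homogeneously on $\xi$, so does $b$. Conjugation by $\Op(e^{ib_0})$, with $b_0$ of degree $0$, adds
$v\cdot\pa_xb_0$ to the term of degree $0$ of $a$. Conjugation by $1+i\Op(b_j)$, with $b_j$ of degree
$-j<0$, adds $v\cdot\pa_xb_j$ to the term of degree $-j$ and leaves the higher terms unchanged. We can
thus make the terms independent of $x$ one after the other. An asymptotic summation gives an elliptic
$B$ of order $0$ such that $B^{-1}(v\cdot D+\Op(a))B$ is microlocally a Fourier multiplier $L$. We take
$U_0=B^{-1}U$ and $U_1=B^{-1}EU$.
\end{demo}

To invert $L$ directly, we would have to know how it depends on $\omega$. We avoid this by counting the
eigenvalues of finite truncations of $H$, which do not depend on $\omega$.

\medskip
\begin{demo}[Proof of Theorem \ref{theo:every}, item 2]
Let $\Pi_j:=\one_{\Lambda\leq2^j}$, and let $\sigma_j$ be the spectrum of $\Pi_jH\Pi_j$ on the range of
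$\Pi_j$. It has $O(4^j)$ elements. Define $\cD_H$ as the set of $\omega\in\cD$ for which there is
$\tau>0$ such that
\begin{equation}\label{equ:dist}
{\rm dist}(\omega,\sigma_j)\geq2^{-\tau j}\quad\hbox{for all large }j .
\end{equation}
For a given $\tau$, the set where (\ref{equ:dist}) fails has dimension at most $2/\tau$. So
$\cD\setminus\cD_H$ has dimension $0$.

Let $\omega\in\cD_H$, and let $\Sigma$, $U_0$, $U_1$ be as in Lemma \ref{lemm:nf}. Take
$m\in C_c^\infty(\R^2\setminus0)$, supported in a thin cone around $\xi^0$, such that
$\sum_{j\geq0}m(2^{-j}\xi)=1$ for large $\xi$ in a thinner cone. Put
\[ A_j:=U_0^{-1}m(2^{-j}D)U_0,\qquad A_j':=U_1^{-1}m(2^{-j}D)U_1 . \]
These operators are in $\Psi^c$ at scale $\hbar=2^{-j}$, and $\sum A_j$ is microlocally the identity
near $\Sigma$. Because $L$ commutes with $m(2^{-j}D)$, we have
\[ PA_j=A_j'P+O(\hbar^\infty). \]
For a fixed large $l$ we also have $(1-\Pi_{j+l})A_j=O(\hbar^\infty)$. For any distribution $u$ and
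large $j$, (\ref{equ:dist}) gives
$\|\Pi_{j+l}A_ju\|\leq C2^{\tau j}\|\Pi_{j+l}P\Pi_{j+l}A_ju\|$. Therefore, for every $N$,
\[ \|A_ju\|\leq C2^{\tau j}\|A_j'Pu\|+C_N2^{-Nj}\|u\|_{-N} . \]
We multiply by $2^{\sigma j}$, use
$\|A_j'Pu\|\leq C2^{-(\sigma+\tau+1)j}\|Pu\|_{\sigma+\tau+1}$, and sum over $j$ and over the components
$\Sigma$. Away from $\Sigma_\omega$ the operator $P$ is elliptic. We obtain, for all $\sigma\geq0$ and
all $N$,
\begin{equation}\label{equ:hypo}
\|u\|_\sigma\leq C_{\sigma,N}\left(\|Pu\|_{\sigma+\tau+1}+\|u\|_{-N}\right),
\end{equation}
the left side being finite whenever the right side is. This estimate remains true if a smoothing
operator is added to $H$, and the rest of the proof uses nothing else.

By (\ref{equ:hypo}), the distributions annihilated by $P$ are smooth and form a space of finite
dimension. By (A2), for $\nu$-almost every $\omega\in\cD_H$ this space is non-zero, so $\omega$ is an
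eigenvalue. Hence the restriction of $\nu$ to $\cD_H$ is carried by a countable set. The spectrum in
$\cD_H$ is thus pure point.

If $\omega\in\cD_H$ is not an eigenvalue, compactness removes the last term of (\ref{equ:hypo}), so
$\|u\|\leq C\|Pu\|_{\tau+1}$ for smooth $u$. By the Hahn-Banach theorem, the equation $Pu_\infty=f$ has a
solution in $\cH^{-\tau-1}$ for each $f\in L^2$. If $f$ is smooth, so is $u_\infty$. The solution of
(\ref{equ:forced}) is then $u(t)=(e^{-i\omega t}-e^{-itH})u_\infty$, which is bounded in $L^2$.
\end{demo}

\begin{demo}[Proof of Theorem \ref{theo:ae}, item 2]
Fix $t_0$ and put $H_0:=H+\eta t_0\Lambda^{-1}$. The set
$N:=J\setminus(\cA\cup\cD_{H_0}\cup\cE)$ is null and does not depend on $V$. We apply Proposition
\ref{prop:random} to $H_0$ and $N$, together with item 2 of Theorem \ref{theo:every}.
\end{demo}

\subsection{Generic symbols}

\begin{lemm}\label{lemm:symb}
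For $h$ in a residual subset of $C^\infty(Y)$, the set $\cA$ is dense in $J$, and for almost every
$\omega\in\cE$ some component of $Z_\omega$ has genus at least $2$.
\end{lemm}

\begin{demo}
For a fixed $\omega$, the set of $h$ such that $\omega\notin J$ or $\omega\in\cA(h)$ is open. It is also
dense. Indeed, adding a small constant makes $\omega$ a regular value. A $C^\infty$-small isotopy of the
closed orientable surface $Z_\omega$ then makes its characteristic foliation Morse-Smale
(\cite{Gi}, see also \cite[Section 6.1]{CdV}), and such a foliation has a hyperbolic attracting point or
cycle. Intersecting over rational $\omega$ gives the first assertion.

By Thom's transversality theorem, for a generic $h$ the section $W$ of $\ker\alpha$ is transversal to the
zero section. Its zeros then form a curve $\Gamma$. A singular point of $\cF_\omega$ is degenerate exactly
when $\Gamma$ is tangent to $Z_\omega$ there, that is, when it is a critical point of $h|_\Gamma$. So for
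almost every $\omega$ all the singular points are non-degenerate. If moreover $\omega\in\cE$, they are all
saddles, by (\ref{equ:lin}). By the Poincar\'e-Hopf theorem, a component containing one of them has
negative Euler characteristic.
\end{demo}

\begin{demo}[Proof of Theorem \ref{theo:gen}, item 3]
The map $H\mapsto h$ is continuous and open, so the conclusions of Lemma \ref{lemm:symb} hold for a residual
set of $H$. Fix such an $H$ and a compact interval $I\subset J$ with $|I\cap\cE|=0$. By Theorem
\ref{theo:every}, Proposition \ref{prop:fibre} applies with $D=\cD_H$. We conclude as for item 2, using
Lemma \ref{lemm:KU} and intervals with rational ends. The last assertion is the second part of Lemma
\ref{lemm:symb}.
\end{demo}

\section{Counting the embedded eigenvalues}\label{sec:weyl}

The usual Szeg\H{o} theorem counts the states with energy in an interval. We need it for a Cantor set of
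positive measure. This is where the term $t_0\Lambda^{-1}$ of (\ref{equ:random}) is used.

\begin{prop}\label{prop:weyl}
Let $n\geq2$, $H\in\Psi^0$ and $H_t:=H+t\Lambda^{-1}$. Define the measures
\[ m_R^t(E):=R^{-n}\tr\big(\one_{\Lambda\leq R}\one_E(H_t)\big),\qquad
m(E):=(2\pi)^{-n}{\rm vol}\{|p|\leq1,\ h\in E\}. \]
If $E$ is a Borel subset of a compact interval of regular values, then
\[ \lim_{R\ra\infty}\int_{-\eta}^\eta|m_R^t(E)-m(E)|\,dt=0 . \]
\end{prop}

\begin{demo}
Let $I'$ be a compact interval of regular values containing $E$ in its interior. Put $\hbar=1/R$ and
$X:=\chi(\hbar\Lambda)$, with $\chi\in C_c^\infty(]0,\infty[)$ real. We first prove the Wegner-type bound
\begin{equation}\label{equ:wegner}
\int_{-\eta}^\eta\|\one_{E'}(H_t)X\|_\HS^2\,dt\leq C_\chi\,\hbar^{-n}|E'|
\end{equation}
for all Borel sets $E'\subset I'$. By additivity, we may assume that
$E'\subset[\omega-\hbar,\omega+\hbar]$ with $\omega\in I'$. Put $P=H-\omega$.

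Choose $T>0$ so small that the trajectories issued from $\supp\chi(|p|)$ stay in a compact subset of
$T^\star M\setminus0$ for times in $[-T,T]$. Let $\phi$ be a Schwartz function with $\phi(0)=1$ and
$\supp\hat\phi\subset\,]-T,T[$. Put $\psi(x):=(1-\phi(x))/x$. Then $\hat\psi$ is bounded and supported in
$[-T,T]$. Define
\[ B_1:=\phi(P/\hbar)X,\qquad B_2:=\psi(P/\hbar)X . \]
Both $|\phi|^2$ and $|\psi|^2$ are $O((1+x^2)^{-1})$. We cut a neighbourhood of $I'$ into intervals of length
$\hbar$ and use (B4) on each of them. On the rest of the spectrum we use $\|X\|^2_\HS=O(\hbar^{-n})$. This
gives $\|B_i\|_\HS^2\leq C\hbar^{1-n}$. By the Fourier inversion formula and (B2), we have
$B_i=\tilde\chi(\hbar\Lambda)B_i+O(\hbar^\infty)$ for some $\tilde\chi\in C_c^\infty(]0,\infty[)$. Hence
\begin{equation}\label{equ:HS}
\|\Lambda^{1/2}B_i\|_\HS^2\leq C\hbar^{-n},\qquad
\|\Lambda^{-1/2}B_2\|_\HS^2\leq C\hbar^{2-n}.
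\end{equation}
Since $\phi(x)+x\psi(x)=1$,
\[ X=B_1+\frac{H_t-\omega}{\hbar}B_2-\frac{t}{\hbar}\Lambda^{-1}B_2 . \]
On the range of $\one_{E'}(H_t)$, the operator $(H_t-\omega)/\hbar$ has norm at most $1$. Lemma
\ref{lemm:av}, with $B=\Lambda^{-1}$, gives
\[ \int\|\one_{E'}(H_t)B'\|_\HS^2\,dt\leq|E'|\,\|\Lambda^{1/2}B'\|_\HS^2 \]
for every operator $B'$ independent of $t$. We apply this to $B_1$, $B_2$ and
$\hbar^{-1}\Lambda^{-1}B_2$. With (\ref{equ:HS}), this proves (\ref{equ:wegner}).

If $\theta$ is a polynomial, $\theta(H_t)$ is a pseudo-differential operator with principal symbol
$\theta(h)$. The local Weyl law \cite[Section 29.1]{Ho} gives $\int\theta\,dm_R^t\ra\int\theta\,dm$. The
measures $m_R^t$ have bounded masses and supports, so this extends to continuous $\theta$.

Let $\delta>0$ and choose $\chi=1$ on $[\delta,1]$. The part $\Lambda\leq\delta R$ contributes at most
$C\delta^n$ to $m_R^t$. So (\ref{equ:wegner}) yields, for large $R$,
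\[ \int_{-\eta}^\eta m_R^t(E')\,dt\leq C\delta^n+C_\chi|E'| . \]
The measure $m$ is absolutely continuous on $I'$. Take $K$ compact and $O\subset I'$ open, with
$K\subset E\subset O$ and $C_\chi|O\setminus K|+m(O\setminus K)<\delta$. Take $\theta$ continuous with
$\one_K\leq\theta\leq\one_O$. Then $|\one_E-\theta|\leq\one_{O\setminus K}$. Hence the upper limit of
$\int|m_R^t(E)-m(E)|\,dt$ is $O(\delta)$.
\end{demo}

\begin{demo}[Proof of Theorem \ref{theo:ae}, item 3]
For each value of $V$, apply Proposition \ref{prop:weyl} to $H+V$ and $E=\cD\cap I$, and then integrate in
$V$. By item 2, the $\varphi_k$ almost surely form a basis of the range of $\one_E(H+Q)$. This gives the Weyl
law. If $|E|>0$, then $m(E)>0$, because $m$ has a positive density on $I$. Along a subsequence the
convergence is almost sure, so the range has infinite dimension. The multiplicities are finite, so there are
infinitely many eigenvalues.
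\end{demo}

\begin{demo}[Proof of Corollary \ref{coro:torus}]
Here $\cM\subset\cA$ and $\cE\cap I=\emptyset$. If the rotation number is rational and all the closed leaves
are hyperbolic, the foliation is Morse-Smale. So the proof of item 3 of Theorem \ref{theo:every} shows that
$I\setminus(\cM\cup\cD_H)$ has dimension $0$. There is no singular continuous spectrum in $\cM$, by
\cite[Theorems 4.1 and 6.1]{CdV}. The three items now follow from our three theorems, once we know that
$|\cD\cap I|>0$ when $\varrho$ is not constant.

For this we use an argument of Herman \cite{He77}. The set $\varrho(\cD\cap I)$ consists of all the
Diophantine numbers of the interval $\varrho(I)$, so it has positive measure. At $\omega_0\in\cD\cap I$ the
Poincar\'e map is smoothly conjugate to a rotation, which gives
$|\varrho(\omega)-\varrho(\omega_0)|\leq C(\omega_0)|\omega-\omega_0|$. A function which is pointwise Lipschitz
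on a null set maps it to a null set. Hence $\cD\cap I$ is not null.

Finally, take an embedded closed curve in $Y$ transversal to $\ker\alpha$. It has a tubular neighbourhood
$S^1_z\times\{\rho<\rho_0\}$ in which the contact structure is $\ker(dz+\rho^2d\vartheta)$, with
$(\rho,\vartheta)$ polar coordinates \cite[Section 2.5]{Ge}. Take $h=1-\rho^2$ for $\rho\leq\rho_0/2$, and
$h<1-\rho_0^2/4$ elsewhere. Let $I$ be a compact interval of positive length in $]1-\rho_0^2/4,1[$. For
$\omega\in I$, the level $Z_\omega$ is one torus. The return map to $\vartheta=0$ is a rotation whose angle is
a non-zero multiple of $1-\omega$. The assumptions of the corollary, with $\varrho$ non-constant, hold for this
$h$ and are stable under small perturbations.
\end{demo}

\section{Open problems}\label{sec:pb}

The following questions are not answered here.
\begin{itemize}
\item On a surface, is $|\cE|=0$ for a generic $h$? By the proof of Lemma \ref{lemm:symb}, this is a purely
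dynamical question about flows on surfaces of genus at least $2$ whose singular points are saddles with
non-zero divergence. With a positive answer, Theorem \ref{theo:gen} would give purely a.c.\ spectrum in all of
$J$ for a generic operator on any closed surface.
\item For $n\geq3$, what is the spectral type on an interval of energies without any channel? We only prove
there that eigenvalues are generically absent.
\item In Corollary \ref{coro:torus}, can singular continuous spectrum occur when $\cM$ is dense in $I$?
\end{itemize}

\section*{Appendices}
\appendix

\section{Facts from spectral theory}\label{app:spec}

Let $H\in\Psi^0$. Since $s>n/2$, the operator $\Lambda^{-s}$ is Hilbert-Schmidt.
\begin{itemize}
\item[(A1)] For almost every $\omega$, the operators $\Lambda^{-s}\cR(\omega\pm i\ep)\Lambda^{-s}$ converge in norm
as $\ep\ra0^+$. This is the theorem of Birman and Entina \cite[Section 6.1]{Ya}. The a.c.\ part of $\mu_f$ has
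density $\pi^{-1}\im\langle\cR(\omega+i0)f,f\rangle$. Its singular part is carried by the set where
$\im\langle\cR(\omega+i\ep)f,f\rangle\ra+\infty$.
\item[(A2)] The finite measure $\nu(E):=\tr(\Lambda^{-s}\one_E(H)\Lambda^{-s})$ has the same null sets as the
spectral projectors. For $\nu$-almost every $\omega$, the equation $Hu=\omega u$ has a non-zero solution in
$\cH^{-s}$ \cite{Be}. Indeed, the Radon-Nikodym derivative of the projectors with respect to $\nu$ is a non-zero
operator $\cH^s\ra\cH^{-s}$ annihilated by $H-\omega$.
\item[(A3)] Let $A$ be a bounded self-adjoint operator with a cyclic vector $g$. The set of real $t$ such that
$A+t\langle\cdot,g\rangle g$ has no eigenvalue in the spectrum of $A$ is a dense $G_\delta$ \cite{Go,DMS}.
\end{itemize}
We recall the proof of the spectral averaging inequality \cite{BS,SW,CH}.

\begin{lemm}\label{lemm:av}
Let $H$ and $B\geq0$ be bounded and self-adjoint. For every Borel set $E$ and every vector $\varphi$,
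\[ \int_\R\|\one_E(H+tB)B^{1/2}\varphi\|^2\,dt\leq|E|\,\|\varphi\|^2 . \]
\end{lemm}

\begin{demo}
Fix $z$ with $\im z>0$. For $\im t\leq0$, put $u:=(H+tB-z)^{-1}B^{1/2}\varphi$ and
$F(t):=\langle B^{1/2}u,\varphi\rangle$. The function $F$ is bounded and holomorphic, and
\[ \im F=-\im t\,\|B^{1/2}u\|^2+\im z\,\|u\|^2\geq0 . \]
At $t=-iy$ this gives $y\|B^{1/2}u\|^2\leq|F|\leq\|B^{1/2}u\|\,\|\varphi\|$, so
$y|F(-iy)|\leq\|\varphi\|^2$. Letting $y\ra\infty$ in Poisson's formula, we get
$\int_\R\im F(t)\,dt\leq\pi\|\varphi\|^2$. Stone's formula and Fatou's lemma give the result for open intervals.
It follows for open sets, and then for Borel sets.
\end{demo}

\section{Facts from semi-classical analysis}\label{app:semi}

We fix a quantization $\Op$ and put $\Op_\hbar(a):=\Op(a(q,\hbar p))$. We denote by $\Psi^c$ the class of
semi-classical operators whose wavefront set $\WF$ is a compact subset of $T^\star M\setminus0$. A remainder
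$O(\hbar^\infty)$ is understood in all the norms $\cH^{-N}\ra\cH^N$. Near a compact subset of
$T^\star M\setminus0$, the operator $H$ is a semi-classical operator with principal symbol $h$. Also, the norm of
$e^{itH}$ on each $\cH^\sigma$ grows at most polynomially in $t$. The following standard statements therefore
apply \cite{Zw,DS}.
\begin{itemize}
\item[(B1)] If $A\in\Psi^c$ and $h\neq\omega$ on $\WF(A)$, then $A=E\,(H-\omega+i\ep)+O(\hbar^\infty)$, with
$E\in\Psi^c$ and $\WF(E)\subset\WF(A)$, uniformly in $0\leq\ep\leq1$.
\item[(B2)] (Egorov) Let $A\in\Psi^c$, and assume that $\Phi_t$ is defined on $\WF(A)$ for $t$ between $0$ and
$T$. Then $e^{-itH/\hbar}Ae^{itH/\hbar}\in\Psi^c$ uniformly for these $t$, with wavefront set
$\Phi_t(\WF(A))$.
\item[(B3)] If $h(z_0)=\omega$ and $dh(z_0)\neq0$, then $H-\omega$ is conjugate to $\hbar D_{x_1}$, microlocally
near $z_0$, by an elliptic semi-classical Fourier integral operator \cite[Section 12.2]{Zw}.
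\item[(B4)] If $\chi\in C_c^\infty(]0,\infty[)$, then
$\|\one_{[\omega,\omega+\hbar]}(H)\chi(\hbar\Lambda)\|_\HS^2\leq C\hbar^{1-n}$, uniformly for $\omega$ in a
compact set of regular values. This follows from the small time trace formula \cite[Chapter 12]{DS}, which by
(B2) involves $H$ only away from the zero section.
\end{itemize}

\end{document}
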